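# The Douady space of a compact Kähler space is Kähler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Douady space of quotients of a coherent sheaf on a compact Kähler space is Kähler. Singularities and nilpotents are allowed on both spaces. This answers a question of Hironaka. We also show that the statement fails for a noncompact Kähler surface. The proof completes the Weil–Petersson class to a finite sequence of classes that is lexicographically positive on positive ∂∂̄-closed currents.

## 1. Introduction

Let $X$ be a complex space and $\mathcal E$ a coherent sheaf on it. The Douady space $\operatorname{Dou}(X,\mathcal E)$ parametrizes the coherent quotients of $\mathcal E$ with compact support [Do]. For $\mathcal E=\mathcal O_X$ it is the space $\operatorname{Dou}(X)$ of compact subspaces of $X$.

Hironaka asked whether the Douady space of a compact Kähler space is Kähler; see the introduction of [Va]. The question is recorded as open in [Ab, §4]. The best previous results known to us are the following.

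- If $X$ is projective, the connected components are projective (Grothendieck [Gr]). The same holds for the space of Cartier divisors on a normal compact space (Fujiki [F2]).
- If $X$ is compact Kähler, the reduced irreducible components are compact and *bimeromorphic* to Kähler manifolds (Fujiki [F1, F3], with [Va]). The connected components are compact (Toma [T1, T2]).
- The Barlet space of *cycles* is Kähler (Varouchas [Va], Barlet–Varouchas [BV]). This gives the Kähler property in some special cases, such as Douady spaces of points on a compact Kähler surface.
- The locus of smooth subvarieties carries a Weil–Petersson Kähler form (Biswas–Schumacher [BS]). On the components meeting that locus, it extends as a positive current with continuous potentials (Axelsson–Schumacher [AS]). This current depends only on the underlying cycle, so in general it is degenerate.

We answer the question in full.

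**Theorem A.** *Let $(X,\omega)$ be a compact Kähler space of dimension $n$ and $\mathcal E$ a coherent sheaf on $X$. Then $\operatorname{Dou}(X,\mathcal E)$, with its possibly nonreduced structure, is Kähler.*

*More precisely, let $S\subset \operatorname{Dou}(X,\mathcal E)$ be a compact analytic subspace, and let $a_0,\dots,a_n\in H^2(S,\mathbb R)$ be the classes attached in §2 to the universal quotient. Then $a_0+c_1a_1+\dots+c_na_n$ is a Kähler class whenever each $c_k$ is sufficiently large in terms of the preceding ones.*

**Corollary B.** *(i) Every compact analytic subspace of the Douady space of an arbitrary Kähler space is Kähler.*

*(ii) If $X$ is compact Kähler and $X\to X'$ is flat and surjective, then $X'$ is Kähler, even if it is nonreduced.*

**Theorem C.** *There is a connected noncompact Kähler surface whose Douady space of length-two subspaces is not Kähler.*

### Method

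We start from the key idea of [AS]. For a family of $d$-dimensional subspaces, the fibre integral of $\omega^{d+1}$ is a positive current, and the geodesic curvature detects its null directions. When $[\omega]=c_1(L)$, its class is the Chern class of the determinant of cohomology of $(L-\mathcal O)^{d+1}$. It is therefore the top coefficient in

$$c_1\big(Rp_*(\mathcal F\otimes L^t)\big)=\sum_k a_k\,t^k/k!,$$

where $\mathcal F$ is the structure sheaf of the family.

We use all the coefficients. In §2 we define them when there is no line bundle $L$, in the spirit of [BFM, Le]. In §3 we show that they have local potentials. In §§4–5 we test them against the extremal currents of Harvey–Lawson duality [HL]. After removing the constant part of the family, either the Weil–Petersson class or the next class is strictly positive on such a current. A related two-step positivity on curves, for moduli of sheaves on K3 surfaces, appears in [LS].

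### Conventions and quoted results

If a complex space $S$ is defined locally by an ideal $\mathcal I$ in a domain $V$, its smooth functions are $C^\infty_V/(\mathcal I+\bar{\mathcal I})$. A *form with potentials* is a section $\theta$ of $C^\infty_{S,\mathbb R}/\operatorname{Im}\mathcal O_S$. The Levi form of its potentials is well defined on Zariski tangent vectors. The form is *Kähler* if this Levi form is positive definite. Equivalently, the potentials extend locally to strictly plurisubharmonic functions. This is the definition in [Va].

The sequence $0\to\mathbb R\to\mathcal O_S\to\operatorname{Im}\mathcal O_S\to0$ is exact, and $C_S^\infty$ is fine. Hence $\theta$ has a class $[\theta]\in H^2(S,\mathbb R)$, and

$$\{[\theta]\}=\ker\big(H^2(S,\mathbb R)\to H^2(S,\mathcal O_S)\big).\tag{1}$$

We normalize $[\theta]$ to be, on a manifold, the de Rham class of $i\partial\bar\partial$ of the potentials. The letter $p$ always denotes projection to the parameter space.

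For $X$ compact Kähler we use two facts about $\operatorname{Dou}(X,\mathcal E)$.

**(D1)** Every irreducible compact analytic subset admits a modification by a compact Kähler manifold [F3, Va].

**(D2)** Every connected component is compact ([T1] for manifolds, [T2] in general).

By (D2), it suffices to prove the second assertion of Theorem A.

## 2. The classes $a_k$

### 2.1. A family of local embeddings

We do not assume that $X$ embeds in a complex manifold. Instead we use a smooth family of local embeddings. Fix once and for all:

- a topological embedding $\rho:X\to\mathbb R^N$;
- a finite open cover $(U_i)$ with locally closed holomorphic embeddings $\phi_i:U_i\to\mathbb C^{m_i}$;
- functions $\chi_i\in C_c^\infty(\mathbb R^N)$ with no common zero on $\rho(X)$ and with $\rho^{-1}(\operatorname{supp}\chi_i)\subset U_i$.

Put $m=\sum m_i$. For small $\varepsilon>0$ let $\tilde X=\{(x,t):|t-\rho(x)|<\varepsilon\}$, and define

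$$\iota:\tilde X\to\mathbb C^m\times\mathbb R^N,\qquad \iota(x,t)=\big((\chi_i(t)\phi_i(x))_i,\ t\big).$$

This map is defined and injective on the closure of $\tilde X$. So it identifies $\tilde X$ with a closed subset of an open set $Q\subset\mathbb C^m\times\mathbb R^N$. We write $(w,t)$ for the coordinates on $Q$ and identify $X$ with $\{t=\rho(x)\}\subset\tilde X$. We shrink $Q$ and $\varepsilon$ freely.

Near a point where $\chi_i(t)\ne0$, write the relevant $\phi_j$ as $\Phi_j\circ\phi_i$ with $\Phi_j$ holomorphic. Use the coordinates

$$w_i'=w_i/\chi_i(t),\qquad w_j'=w_j-\chi_j(t)\Phi_j(w_i')\quad(j\ne i).$$

They are holomorphic in $w$ and smooth in $t$. In these coordinates

$$\iota(x,t)=(\phi(x),t),\tag{2}$$

where $\phi$ is a holomorphic embedding independent of $t$.

### 2.2. Resolutions

Let $S$ be a compact complex space and $\mathcal F$ a coherent sheaf on $X\times S$. Assume that $\mathcal F$ is $S$-flat or that $S$ is smooth. Choose a topological embedding $\rho':S\to\mathbb R^{N'}$, with coordinates $t'$, and put $\mathbf t=(t,t')$.

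For a coherent sheaf $\mathcal G$ on a complex space, let $\mathcal G^{\mathbf t}$ be the sheaf of germs of smooth functions of $\mathbf t$ with values in the Fréchet spaces $\mathcal G(U)$. This functor is exact, by Cartan's Theorem B and the exactness of $C^\infty(\text{ball},-)$ on Fréchet spaces. In particular $\mathcal G^{\mathbf t}=\mathcal G\otimes_{\mathcal O}\mathcal O^{\mathbf t}$.

Taking germs along $t'=\rho'(s)$ gives sheaves on $Q\times S$:

$$\mathcal P=\mathcal O_{\mathbb C^m\times S}^{\mathbf t},\qquad \tilde{\mathcal F}=\iota_*\mathcal F^{\mathbf t}.$$

The stalks of $\mathcal P$ are local rings. By (2), the map $\iota^*:\mathcal P\to\iota_*\mathcal O^{\mathbf t}_{X\times S}$ is surjective, and it makes $\tilde{\mathcal F}$ a $\mathcal P$-module.

Under either hypothesis, $\phi_*\mathcal F$ has local finite free resolutions of bounded length on $\mathbb C^m\times S$. By (2) and exactness, so does $\tilde{\mathcal F}$ over $\mathcal P$.

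On the compact set $X\times S$ the sheaf $\mathcal P$ is fine, because we have partitions of unity in $\mathbf t$. Hence every module of finite type there is generated by finitely many global sections. Taking successive kernels and using Schanuel's lemma, we obtain a finite resolution

$$(E^\bullet,v)\to\tilde{\mathcal F}$$

by direct summands of free $\mathcal P$-modules of finite rank. It is unique up to homotopy equivalence. Locally it is homotopy equivalent to a holomorphic resolution of $\phi_*\mathcal F$ tensored with $\mathcal P$. After shrinking $Q$, it is therefore defined, and is a resolution, on $Q\times S$.

### 2.3. Definition and first properties

Evaluating functions at points turns $E$ into a complex of topological vector bundles on $Q\times S$, exact off $\tilde X\times S$. The space $\tilde X$ is the product of $X$ with an $N$-ball. By Alexander duality and the Künneth formula, the localized Chern character of $E$ lies in

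$$\operatorname{ch}_j(E)\in H^{2j}_{\tilde X\times S}(Q\times S,\mathbb R)=\bigoplus_b H_{2m-2j+b}(X,\mathbb R)\otimes H^b(S,\mathbb R).$$

**Definition.** For $k\geq0$, the class $a_k(\mathcal F)\in H^2(S,\mathbb R)$ is obtained by pairing the component $b=2$ of $\operatorname{ch}_{m+1-k}(E)$ with $[\omega]^k$. It is zero for $k>n$.

The class does not depend on $\rho'$, since two choices can both be compared with their product.

**Lemma 2.1.**

*(a) The classes $a_k$ are additive in short exact sequences. For flat families they commute with base change. In particular they vanish on constant families.*

*In (b) and (c), let $Y$ be a compact connected manifold of dimension $r\ge1$ and $\mathcal G$ a coherent sheaf on $X\times Y$.*

*(b) Suppose $\dim\operatorname{Supp}\mathcal G\le r+k-1$, and let $\sum m_W[W]$ be the cycle of $\mathcal G$ in dimension $r+k-1$. Then $a_k(\mathcal G)$ is the class of $\sum m_WT_W$, where*

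$$T_W=p_*(\omega^k\wedge[W]).$$

*(c) Suppose $\mathcal G$ is an $\mathcal O_{Z\times Y}$-module, where $Z\subset X$ is reduced of pure dimension $k$, with components $Z_i$. Then for general points $z_i\in Z_i$,*

$$a_k(\mathcal G)=\sum_i\Big(\int_{Z_i}\omega^k\Big)\,c_1\big(\mathcal G|_{\{z_i\}\times Y}\big).$$

*Proof.* (a) Additivity follows from the horseshoe lemma. For $g:S_1\to S$, choose an embedding of $S_1$ whose coordinates include $\rho'\circ g$. If $\mathcal F$ is flat, its local holomorphic resolutions remain resolutions after base change. So the pullback of $E$ is a resolution for the pulled-back family.

For (b) and (c), take $\rho'$ smooth. Let $C\subset X\times Y$ be an analytic set containing $\operatorname{Supp}\mathcal G$, and let $\tilde C$ be its preimage in $\tilde X\times Y$. The complex $E$ is exact off $\tilde C$. Thus $\operatorname{ch}_{m+1-k}(E)$ comes from a class

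$$\sigma\in H^{2m+2-2k}_{\tilde C}(Q\times Y)=H_{2(r+k-1)}(C),$$

and $a_k(\mathcal G)$ is Poincaré dual to $p_*([\omega]^k\cap\sigma)$.

Let $U\subset X$ be a small open set. By (2), the restriction of $\sigma$ to the Borel–Moore homology of $C\cap(U\times Y)$ can be computed on a slice $t=\text{const}$. On that slice, $E$ computes the usual localized Chern character [AH] of $\phi_*\mathcal G$ on a manifold $V\times Y$, with $V\subset\mathbb C^m$ open.

(b) Take $C=\operatorname{Supp}\mathcal G$. Then $\sigma$ is a combination of the classes $[W]$, and its coefficients can be read off at general points. They are the multiplicities $m_W$, because the leading term of the localized Chern character is the cycle class.

(c) Take $C=Z\times Y$. Only the component of $\sigma$ in

$$H_{2k}(Z)\otimes H_{2r-2}(Y)=\bigoplus_i[Z_i]\otimes H^2(Y)$$

contributes. Its $i$-th term can be read off over a small ball $\Delta\subset Z_{\rm reg}$ around $z_i$. This ball has trivial normal bundle in $V$, so the Koszul resolution identifies the term with $c_1(\mathcal G|_{\Delta\times Y})\in H^2(Y)$. By generic flatness over $Z$, this equals $c_1(\mathcal G|_{\{z_i\}\times Y})$. ∎

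## 3. The classes have local potentials

**Proposition 3.1.** *If $\mathcal F$ is $S$-flat, then $a_k(\mathcal F)$ maps to zero in $H^2(S,\mathcal O_S)$.*

The proof is a version of Bott's vanishing argument [Bo] for connections whose coefficients are differential operators. It borrows superconnections and traces on algebra extensions from Quillen [Q], and the construction in Step 2 from Toledo–Tong and Block [Bl]. The use of the Weyl algebra comes from algebraic index theory [BNT]. We give the full argument.

### 3.1. A trace

Let $F_1=\mathbb C\langle y,q\rangle$ be the free algebra, and let $J_1$ be the two-sided ideal generated by $qy-yq-1$. Put $F=F_1^{\otimes m}$. Let $J$ be the kernel of its map onto the Weyl algebra $\mathsf W=(F_1/J_1)^{\otimes m}$.

Both $F$ and $\mathsf W$ contain $\mathbb C[y_1,\dots,y_m]$. Both are graded by *weight*, where $y_i$ has weight $1$ and $q_i$ has weight $-1$.

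**Lemma 3.2.** *There is a linear map $\tau:F\to\mathbb C$, vanishing in nonzero weights, such that*

$$\tau(ab)=\tau(ba),\qquad\tau(1)=1,\qquad\tau(J^{m+1})=0.$$

*Proof.* Let $F_1$ act on the polynomials of degree $<\nu$. Here $q$ acts by differentiation, and $y$ by multiplication followed by truncation.

A word of nonzero weight has zero diagonal. Let $a$ be a word of weight zero, and let $h\ge0$ be the largest weight of a final segment of $a$. The diagonal entry of $a$ at $y^j$ is a polynomial $P_a(j)$ if $j+h<\nu$, and is zero otherwise. It follows that the trace of every $a\in F_1$ is a polynomial in $\nu$ for large $\nu$.

Define $\tau_1(a)$ to be the coefficient of $\nu$ in this polynomial. Then $\tau_1$ is a trace, it vanishes in nonzero weights, and $\tau_1(1)=1$.

The element $qy-yq-1$ acts as $-\nu\pi$, where $\pi$ is the coordinate projection onto $y^{\nu-1}$. For words $a,b$, the number $\operatorname{tr}(\pi a\pi b)$ is a product of two last diagonal entries, so it is polynomial in $\nu$. The trace polynomial of an element of $J_1^2$ is therefore divisible by $\nu^2$. Thus $\tau_1(J_1^2)=0$.

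Take $\tau=\tau_1^{\otimes m}$. The ideal $J^{m+1}$ is spanned by tensors with at least one factor in $J_1^2$, so $\tau$ kills it. ∎

### 3.2. Proof of Proposition 3.1

**Step 1: a connection with scalar curvature.** By the Poincaré lemma, germs along $X$ of forms in $t$ with values in $\mathcal O_X$ form a fine resolution of $\mathcal O_X$. The scalar forms give a fine resolution of $\mathbb C$. So $[\omega]$ is represented by a closed 2-form $\gamma$ near $\rho(X)\subset\mathbb R^N$. By (1), we have $\gamma=d_t\beta$ for an $\mathcal O_X$-valued 1-form $\beta$.

Work on $X\times S$. Write $\partial_a=\partial/\partial\mathbf t_a$ and $\beta=\sum\beta_a\,d\mathbf t_a$. Choose $\xi_a^i\in\Gamma(\mathcal P)$ with $\iota^*\xi_a^i=\partial_a(\iota^*w_i)$, where now $w_1,\dots,w_m$ are the scalar coordinates of $\mathbb C^m$. Put $\xi_a=\sum_i\xi_a^i\,\partial/\partial w_i$. The chain rule gives

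$$\partial_a\circ\iota^*=\iota^*\circ(\partial_a+\xi_a).\tag{3}$$

Hence the coefficients of the vector field $\eta_{ab}=[\partial_a+\xi_a,\partial_b+\xi_b]$ lie in $\ker\iota^*$.

Let $\mathcal D=\mathcal P[\partial/\partial w_1,\dots,\partial/\partial w_m]$ be the sheaf of differential operators in $w$. Let $\mathcal N=\tilde{\mathcal F}\otimes_{\mathcal P}\mathcal D$, a right $\mathcal D$-module. For $u\in\mathbb R$ define

$$\nabla_a(f\otimes P)=(\partial_af+u\beta_af)\otimes P+f\otimes(\partial_aP+\xi_aP),$$

where $\partial_aP$ means differentiation of the coefficients. This is well defined by (3), and it satisfies the Leibniz rule for right multiplication by $\mathcal D$. Since $f\otimes\eta_{ab}P=0$, its curvature is $\nabla^2=u\gamma$.

**Step 2: lifting to the resolution.** Take global sections over $X\times S$, which is an exact functor on $\mathcal P$-modules. As $\mathcal D$ is free over $\mathcal P$, the complex $\mathbf E=\Gamma(E\otimes\mathcal D)$ is a finite projective resolution of $\mathbf N=\Gamma(\mathcal N)$ over $\Gamma(\mathcal D)$.

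Let $\Lambda$ be the exterior algebra on the $d\mathbf t_a$. By *total degree* we mean form degree plus degree in the complex. We construct a superconnection of total degree one on $\mathbf E\otimes\Lambda$,

$$A=v+A_1+A_2+\cdots,\qquad A^2=u\gamma.\tag{4}$$

Here $A_1$ is a connection, and $A_j$ is linear of form degree $j$ for $j\ge2$.

By projectivity, $\nabla$ lifts degree by degree to a connection $A_1$ with $[v,A_1]=0$. Let $j\ge2$, and suppose that $(v+\dots+A_{j-1})^2-u\gamma$ has no terms of form degree $<j$. Let $R_j$ be its term of form degree $j$. The Bianchi identity gives $[v,R_j]=0$, so $R_j$ defines a class in $\operatorname{Ext}^{2-j}(\mathbf N,\mathbf N)\otimes\Lambda^j$.

For $j>2$ this group is zero. For $j=2$ the class is $\nabla^2-u\gamma=0$. We can therefore choose $A_j$ with $[v,A_j]=-R_j$. This proves (4).

Write $E$ as the image of a graded idempotent matrix $e$ over $\mathcal P$. Then $A=e\,d_{\mathbf t}+\Theta$ for a matrix $\Theta$ over $\mathcal D\otimes\Lambda$. Carry out the construction for $u=0,1,\dots,m+1$. Shrink $Q$ so that all these matrices and identities extend to $Q\times S$.

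The degree map $H^{2m}(Q,Q\setminus\tilde X)=H_0(X)\to\mathbb R$ is evaluation on a relative homology class $\zeta$. This class is carried by a compact polyhedral pair $(M,M')\subset(Q,Q\setminus\tilde X)$. By definition, $a_k(\mathcal F)$ is the slant product of $\gamma^k\operatorname{ch}_{m+1-k}(E)$ with $\zeta$. By the Künneth formula, it suffices to prove that

$$\gamma^k\operatorname{ch}_{m+1-k}(E)\ \text{ maps to }0\text{ in }\ H^{2m+2}\big((M,M')\times S,\ p^{-1}\mathcal O_S\big).\tag{5}$$

**Step 3: Taylor expansion.** Consider germs, along $t'=\rho'(s)$, of smooth forms in $(w,\mathbf t)$ with values in $\mathcal O_S$. With the de Rham differential $d=d_w+d_{\mathbf t}$, they form a fine resolution of $p^{-1}\mathcal O_S$. The scalar forms among them resolve $\mathbb C$.

Let $\Omega$ and $\Omega'$ be the algebras of sections over $M\times S$ and $M'\times S$. The restriction $\Omega\to\Omega'$ is surjective, and its kernel $\Omega_{\rm rel}$ computes the cohomology in (5).

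For a weight-graded vector space $G$, let $\Omega\hat\otimes G$ be the space of series $\sum_{i\ge i_0}g_i$ with $g_i\in\Omega\otimes G_i$. Taylor expansion

$$f\mapsto\hat f=\sum_\alpha\frac{\partial_w^\alpha f}{\alpha!}\,y^\alpha,\qquad \partial/\partial w_i\mapsto q_i$$

is a ring homomorphism from the sections of $\mathcal D\otimes\Lambda$ to $\Omega\hat\otimes\mathsf W$. It commutes with $d_{\mathbf t}$. Let $\hat E$ be the projective $\Omega^0[[y]]$-module defined by $\hat e$.

On column vectors over $\Omega\hat\otimes\mathsf W$, consider the operator

$$\delta=d_w-\sum_i dw_i\,q_i.$$

It has square zero, and it supercommutes with $d_{\mathbf t}$ and with left multiplication by every Taylor expansion. Therefore $\hat e\,d_{\mathbf t}+\hat\Theta+\delta$ is a superconnection on $\hat E\otimes_{\Omega^0[[y]]}(\Omega\hat\otimes\mathsf W)$ with square $u\gamma$. It has the form $\hat e\,d+\hat v+\Theta_+$, where the entries of $\Theta_+$ have positive form degree.

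Lift the entries of $\Theta_+$ from $\mathsf W$ to $F$, preserving degrees, and multiply the lifted matrix by $\hat e$ on both sides. This gives a superconnection $\mathbb A$ of total degree one on $\hat E\otimes(\Omega\hat\otimes F)$. Its part of form degree zero is $\hat v$, and

$$R:=\mathbb A^2-u\gamma\quad\text{has entries in }\Omega\hat\otimes J.\tag{6}$$

Extend $\tau$ to $\Omega\hat\otimes F$ by applying it to the term of weight zero. Composing with the matrix supertrace gives an $\Omega$-valued supertrace $\operatorname{Str}_\tau$. The weight-zero term of a product is a finite sum. So by Lemma 3.2 and (6), $\operatorname{Str}_\tau$ kills every product with at least $m+1$ factors $R$.

**Step 4: a relative characteristic form.** Over $\Omega'^0[[y]]$ the complex $(\hat E,\hat v)$ is contractible. Indeed, it is contractible modulo $(y)$, by a partition of unity, because $M'$ misses $\tilde X$. If $h_0$ lifts a contraction, then $[\hat v,h_0]$ is invertible and $h_1=h_0[\hat v,h_0]^{-1}$ is a contraction. The contraction $h=h_1\hat vh_1$ also satisfies $h^2=0$.

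Extend $h$ to an endomorphism of $\hat E$ of degree $-1$, and put $V=\hat v+h$. Then $V^2=1$ over $\Omega'$.

Now let $\mathbb B$ be any $\mathbb Z/2$-graded superconnection on $\hat E\otimes(\Omega\hat\otimes F)$ whose part of form degree zero equals $V$ over $\Omega'$. Fix $\ell>2m+N+N'+1$ and put

$$c(\mathbb B)=\operatorname{Str}_\tau\,(1+u\gamma-\mathbb B^2)^\ell.$$

This form is closed by the Bianchi identity. Over $\Omega'$, the matrix $1+u\gamma-\mathbb B^2$ has positive form degree, so its $(\ell-1)$-st power is zero. Thus $c(\mathbb B)\in\Omega_{\rm rel}$. Along a segment $\mathbb B_\lambda$ of such superconnections,

$$\frac{d}{d\lambda}c(\mathbb B_\lambda)=-\ell\;d\operatorname{Str}_\tau\Big(\dot{\mathbb B}_\lambda\,(1+u\gamma-\mathbb B_\lambda^2)^{\ell-1}\Big).$$

So the class of $c(\mathbb B)$ in $H^*(\Omega_{\rm rel})$ does not depend on $\mathbb B$.

First take $\mathbb B=\mathbb A+h$. Then

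$$\mathbb B^2-u\gamma=R+[\mathbb A,h]+h^2,$$

and the three terms have total degrees $2$, $0$ and $-2$. Every term of $c(\mathbb B)$ of degree $2m+2$ therefore contains at least $m+1$ factors $R$. Hence

$$[c(\mathbb B)]_{2m+2}=0.\tag{7}$$

**Step 5: identification of the class.** Setting $y=0$ and evaluating at points maps $\Omega^0[[y]]$ to the continuous functions on $M\times S$. A matrix is invertible exactly when its evaluation is, and the scalar smooth functions have dense image. So projective modules with isomorphic evaluations are isomorphic: one approximates an isomorphism and its inverse.

It follows that the even and odd parts $\hat E^\pm$ are induced from smooth bundles $E_0^\pm$ defined near $M\times S$ in $\mathbb C^m\times\mathbb R^{N+N'}$.

Over $\Omega'$, the involution $V$ consists of an isomorphism $g:\hat E^+\to\hat E^-$ and its inverse. Choose a smooth $g_0:E_0^+\to E_0^-$ near $M'\times S$ whose evaluation is close to that of $g$. Then $g_0^{-1}g$ has evaluation close to the identity. Using a cutoff function, it extends to an automorphism of $\hat E^+$.

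After changing our identification by this automorphism, $V$ is induced over $\Omega'$ by the smooth odd involution $V_0=g_0+g_0^{-1}$. The triple $(E_0^+,E_0^-,g_0)$ represents the class of $E$ in $K^0((M,M')\times S)$.

Choose a graded connection $\nabla_0$ on $E_0$ for which $V_0$ is parallel on a neighbourhood of $M'\times S$. Choose a cutoff $\chi$ supported in that neighbourhood and equal to $1$ near $M'\times S$. For $\mathbb B=\nabla_0+\chi V_0$ we have

$$\mathbb B^2=\nabla_0^2+\chi^2+d\chi\,V_0.$$

Where $V_0$ is parallel, the two halves of $E_0$ have the same curvature, the term $d\chi\,V_0$ is off-diagonal, and $d\chi\wedge d\chi=0$. So all powers of $\mathbb B^2$ and of $\nabla_0^2$ have zero supertrace there. Since $\tau(1)=1$, we obtain everywhere

$$c(\mathbb B)=\operatorname{Str}(1+u\gamma-\nabla_0^2)^\ell.$$

By (7), the form $\operatorname{Str}(u\gamma-\nabla_0^2)^{m+1}$ is exact in $\Omega_{\rm rel}$. By ordinary Chern–Weil theory, $\operatorname{Str}\nabla_0^{2j}$ represents a fixed nonzero multiple of $\operatorname{ch}_j(E)$. Thus a polynomial in $u$ of degree at most $m+1$, whose coefficients are nonzero multiples of the classes in (5), vanishes at $m+2$ points. This proves (5) and the proposition. ∎

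## 4. Harmonic measures

Let $S$ be a compact complex space. Choose a continuous Hermitian norm on its Zariski tangent spaces, and let $\Sigma$ be the compact space of unit tangent vectors. A real smooth function $\varphi$ has a Levi form $L\varphi\in C(\Sigma)$. A form with potentials likewise defines a function on $\Sigma$.

A finite positive measure $\mu$ on $\Sigma$ is *harmonic* if $\int L\varphi\,d\mu=0$ for all $\varphi$. Such measures play the role of positive $\partial\bar\partial$-closed currents of bidimension $(1,1)$, and they also see nilpotent tangent directions. For $A\subset S$, we write $\mu(A)$ for the mass lying over $A$. Let $\mathcal M$ be the compact convex set of harmonic probability measures.

For every closed analytic set $A\subset S$ there is a function $\psi_A\le0$, smooth on $S\setminus A$, such that

$$\psi_A\to-\infty\text{ along }A,\qquad L\psi_A\ge-C.\tag{8}$$

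To construct it, take local generators $f_{ij}$ of the ideal of $A$ on a finite cover. After shrinking the cover, the functions $\log\sum_j|f_{ij}|^2$ have bounded differences. Add to each a smooth function that vanishes on a smaller chart and is very negative near the boundary. Then take the regularized maximum and subtract a constant.

The next lemma uses a standard cutoff argument; compare [DS].

**Lemma 4.1.** *Let $A\subset S$ be closed analytic, and let $\nu$ be a finite positive measure with $\nu(A)=0$. If $\int L\varphi\,d\nu=0$ for all $\varphi$ vanishing near $A$, then $\nu$ is harmonic.*

*Proof.* Let $\kappa$ be smooth, convex and nondecreasing, with $\kappa=0$ on $(-\infty,-1]$ and $\kappa(0)=1$. Put $u_j=\kappa(\psi_A/j)$. Then $0\le u_j\le1$, each $u_j$ vanishes near $A$, and $u_j\to1$ off $A$.

We have $Lu_j\ge-C'/j$ and $\int Lu_j\,d\nu=0$, so $\int|Lu_j|\,d\nu\to0$. The identity $\int L(u_j^2)\,d\nu=0$ then gives $\int|\partial u_j|^2d\nu\to0$. For any $\varphi$, expanding $\int L(u_j\varphi)\,d\nu=0$ and letting $j\to\infty$ gives $\int L\varphi\,d\nu=0$. ∎

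From now on $S$ is a compact subspace of $\operatorname{Dou}(X,\mathcal E)$, and $\mu$ is an extreme point of $\mathcal M$. Thus every harmonic measure $\nu\le\mu$ is proportional to $\mu$.

Applying Lemma 4.1 to $1_{S\setminus A}\,\mu$ shows that $\mu(A)\in\{0,1\}$ for every closed analytic set $A$. Let $B$ be a minimal closed analytic set with $\mu(B)=1$, with its reduced structure. Then $B$ is irreducible, and its proper analytic subsets have mass zero.

Let $f_{ij}$ be local generators of the ideal of $B$, and let $(\lambda_i)$ be a partition of unity. Over $B$, the Levi form of $\sum\lambda_i|f_{ij}|^2$ is $\sum\lambda_i|df_{ij}|^2$. Its integral is zero, so $\mu$-almost every vector is tangent to $B$. In particular $r=\dim B\ge1$.

By (D1), there is a modification $g:Y\to B$ with $Y$ a compact Kähler manifold. We write $Y^\circ=g^{-1}(B\setminus A)$, where $A\subsetneq B$ is an analytic set so large that $g$ is an isomorphism over $B\setminus A$. We enlarge $A$ whenever necessary.

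Then $Y^\circ$ is a closed submanifold of $S\setminus A$, and $\mu$ is a measure on $TY^\circ$. Proper analytic subsets of $Y$ have mass zero. Every $\varphi\in C_c^\infty(Y^\circ)$ extends smoothly to $S$, so it satisfies $\int L\varphi\,d\mu=0$.

**Lemma 4.2.**

*(a) Let $u$ be a bounded real smooth function on $Y^\circ$. If $\partial u=0$ and $Lu=0$ hold $\mu$-almost everywhere, then $u$ is $\mu$-almost everywhere constant.*

*(b) Let $\theta$ be a form with potentials on $S$. Let $T$ be a closed positive $(1,1)$-current on $Y$ in the class $g^*[\theta]$, smooth on $Y^\circ$. Then*

$$\int\theta\,d\mu\ \ge\ \int T\,d\mu\ \ge\ 0.$$

*In particular, $\int\theta\,d\mu=0$ if $g^*[\theta]=0$.*

*Proof.* (a) We may assume $0\le u\le1$. If $\varphi$ vanishes near $A$, then

$$\int u\,L\varphi\,d\mu=\int L(u\varphi)\,d\mu=0.$$

By Lemma 4.1 the measure $u\mu$ is harmonic. It is therefore proportional to $\mu$.

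(b) By the $\partial\bar\partial$-lemma, $T=g^*\theta+i\partial\bar\partial\varphi$ with $\varphi$ quasi-plurisubharmonic. So $\varphi$ is bounded above, and it is smooth on $Y^\circ$.

Let $\kappa$ be smooth and convex, with $\kappa=0$ on $(-\infty,0]$ and $\kappa'=1$ on $[1,\infty)$. Put $f=\varphi+\varepsilon\psi_A+j$. By (8), the function $\kappa(f)$ has compact support in $Y^\circ$, and

$$0=\int L(\kappa(f))\,d\mu\ge\int\kappa'(f)\,(T-\theta-C\varepsilon)\,d\mu.$$

As $j\to\infty$, $\kappa'(f)$ increases to $1$. Pass to this limit, and then let $\varepsilon\to0$. For the last assertion, apply the inequality to $\pm\theta$ with $T=0$. ∎

## 5. Positivity

We keep $\mu$ and $Y$ as in §4. The first lemma applies the geodesic curvature argument of [AS] along $\mu$.

**Lemma 5.1.** *Let $W\subset X\times Y$ be irreducible of dimension $r+k-1$. The closed positive current $T_W=p_*(\omega^k\wedge[W])$ is smooth on a dense Zariski open set. If $p(W)=Y$ and $\int T_W\,d\mu=0$, then $W=Z\times Y$ for some $Z\subset X$.*

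*Proof.* If $p(W)\ne Y$, then $T_W$ vanishes off $p(W)$. So assume $p(W)=Y$. Take a resolution $\tilde W$ of $W$, with projections $f:\tilde W\to Y$ and $\pi:\tilde W\to X$. We may assume that $f$ is a submersion over $Y^\circ$, with fibres of dimension $d=k-1$. There $T_W=f_*\pi^*\omega^{d+1}$ is smooth.

Let $0\ne\xi\in T_yY^\circ$. For $x\in f^{-1}(y)$, put $P_x=df_x^{-1}(\mathbb C\xi)$, a space of dimension $d+1$. The number $T_W(\xi)$ is the integral over the fibre of a continuous nonnegative density. Since $\omega$ is Kähler, this density is positive exactly where $d\pi|_{P_x}$ is injective. So if $T_W(\xi)=0$, then $d\pi|_{P_x}$ has rank at most $d$ for every $x$ in the fibre.

For a real smooth $(d,d)$-form $\alpha$ on $X$, put $u_\alpha=f_*\pi^*\alpha$ on $Y^\circ$. This function is bounded by a multiple of $f_*\pi^*\omega^d$, which is a positive constant.

If $T_W(\xi)=0$, the forms $\pi^*\partial\alpha$ and $\pi^*\partial\bar\partial\alpha$ vanish on each $P_x$, because they have holomorphic degree $d+1$. Hence $\partial u_\alpha(\xi)=Lu_\alpha(\xi)=0$. By Lemma 4.2(a), each $u_\alpha$ is almost everywhere constant.

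Apply this to a countable dense family of forms $\alpha$. It follows that the nonzero $d$-cycles $\pi_*[f^{-1}(y)]$ coincide for almost all $y$. Let $Z$ be their support. The analytic set $\{y:Z\times\{y\}\subset W\}$ has full mass, so it equals $Y$. As $W$ is irreducible of dimension $r+d$, we conclude that $W=Z\times Y$. ∎

**Lemma 5.2.** *Let $H$ be a finite-dimensional vector space and $\mathcal V$ a coherent quotient of $H\otimes\mathcal O_Y$. Then $c_1(\mathcal V)$ contains a closed positive current $T_{\mathcal V}$, smooth on a dense Zariski open set, with the following property. If $\operatorname{rk}\mathcal V>0$ and $\int T_{\mathcal V}\,d\mu=0$, then the kernel of $H\otimes\mathcal O_Y\to\mathcal V$ lies in $H'\otimes\mathcal O_Y$ for a proper subspace $H'\subsetneq H$.*

*Proof.* Let $e=\operatorname{rk}\mathcal V$. The class $c_1(\mathcal V)$ is the sum of the effective divisor of the torsion of $\mathcal V$ and the class of the line bundle $(\bigwedge^e\mathcal V)^{**}$. A basis of $\bigwedge^eH$ gives Plücker sections of this line bundle. They define a singular metric with semipositive curvature. Let $T_{\mathcal V}$ be the sum of this curvature current and the divisor.

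Where $\mathcal V$ is locally free, $T_{\mathcal V}$ is the pullback of a Kähler form under the classifying map $h$ to the Grassmannian of quotients of $H$. If its integral vanishes, then $dh=0$ almost everywhere.

Apply Lemma 4.2(a) to the compositions of $h$ with the coordinates of a smooth embedding of the Grassmannian. We find that a single fibre of $h$ has full mass. This fibre is defined by linear equations in the Plücker sections, so these equations hold on all of $Y$. Thus $h$ is constant, and we take $H'$ to be the kernel of the corresponding quotient. ∎

Let $\mathcal F$ be the universal quotient on $X\times S$. By Proposition 3.1 and (1), we can choose forms with potentials $\theta_k$ representing $a_k=a_k(\mathcal F)$. Take $\theta_k=0$ for $k>n$. Put

$$I_k(\mu)=\int\theta_k\,d\mu.$$

**Proposition 5.3.** *For every extreme point $\mu$ of $\mathcal M$, the vector $(I_n(\mu),\dots,I_0(\mu))$ is nonzero, and its first nonzero entry is positive.*

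*Proof.* **Removing the constant part.** Pull the universal quotient back to $X\times Y$ and write it as $\mathcal F_Y=\mathcal E_Y/\mathcal K$. By flatness, each fibre $\mathcal K_y$ is a subsheaf of $\mathcal E$. Define

$$\mathcal H=\sum_{y\in Y}\mathcal K_y\subset\mathcal E.\tag{9}$$

Since $X$ is compact, finitely many summands suffice, so $\mathcal H$ is coherent.

We have $\mathcal K\subset\mathcal H_Y$. Indeed, a local section of $(\mathcal E/\mathcal H)_Y$ is a holomorphic function of $y$ with values in a Fréchet space of sections of $\mathcal E/\mathcal H$. It is zero if all its values are zero.

Put $\mathcal G=\mathcal H_Y/\mathcal K$. By the exact sequence

$$0\to\mathcal G\to\mathcal F_Y\to(\mathcal E/\mathcal H)_Y\to0$$

and Lemma 2.1(a), we have $g^*a_k=a_k(\mathcal G)$ for all $k$.

The map from $Y$ to the Douady space is not constant, so $\mathcal G\ne0$. As a subsheaf of a flat sheaf, $\mathcal G$ has no $\mathcal O_Y$-torsion. Hence every component of its support maps onto $Y$. Write $\dim\operatorname{Supp}\mathcal G=r+d$, with $0\le d\le n$.

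**The Weil–Petersson term.** By Lemmas 2.1(b) and 4.2(b), we have $I_k(\mu)=0$ for $k>d+1$, and

$$I_{d+1}(\mu)\ge\sum_W m_W\int T_W\,d\mu\ge0.$$

Here $W$ runs over the components of $\operatorname{Supp}\mathcal G$ of dimension $r+d$. If $I_{d+1}(\mu)>0$, we are done. Otherwise Lemma 5.1 shows that these components are of the form $Z_i\times Y$. We show that in this case $I_d(\mu)>0$.

**The next term.** Let $\mathcal I$ be the ideal of the reduced space $Z=\bigcup Z_i$. For large $l$, the sheaf $\mathcal I^l\mathcal G$ has support of dimension at most $r+d-1$. Let $\sum m_{W'}[W']$ be its cycle in that dimension.

For $0\le j<l$, the sheaf $\mathcal G_j=\mathcal I^j\mathcal G/\mathcal I^{j+1}\mathcal G$ is a quotient of $(\mathcal I^j\mathcal H/\mathcal I^{j+1}\mathcal H)_Y$. Choose general points $z_i\in Z_i$. Each restriction $\mathcal V_{ij}=\mathcal G_j|_{\{z_i\}\times Y}$ is then a quotient of a trivial bundle.

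By Lemma 2.1, the class $g^*a_d$ contains the positive current

$$\sum_{W'}m_{W'}T_{W'}+\sum_{i,j}\Big(\int_{Z_i}\omega^d\Big)T_{\mathcal V_{ij}},$$

which is smooth on a dense Zariski open set. By Lemma 4.2(b), it remains to prove $\int T_{\mathcal V_{10}}\,d\mu>0$.

Put $z=z_1$ and $H=\mathcal H_z/\mathfrak m_z\mathcal H_z$. Then

$$\mathcal V_{10}=\operatorname{coker}\big(\mathcal K|_{\{z\}\times Y}\to H\otimes\mathcal O_Y\big).$$

This sheaf has positive rank by Nakayama's lemma, since $\{z\}\times Y\subset\operatorname{Supp}\mathcal G$. If the integral were zero, Lemma 5.2 would give a proper subspace of $H$ containing the image of every $\mathcal K_y$. This contradicts (9). ∎

## 6. Proofs of the main results

### Proof of Theorem A

Suppose first that $\mathcal M\neq\emptyset$. Minimize $I_n$ on $\mathcal M$, then minimize $I_{n-1}$ among the minimizers, and so on. The final set is a nonempty compact face of $\mathcal M$. By the Krein–Milman theorem it contains an extreme point of $\mathcal M$. So the lexicographic minimum of $(I_n,\dots,I_0)$ is positive, and the conclusion of Proposition 5.3 holds for *every* $\mu\in\mathcal M$.

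Define the compact sets

$$\mathcal M_k=\{\mu\in\mathcal M: I_j(\mu)=0\text{ for all }j>k\}.$$

On $\mathcal M_k$ we have $I_k\ge0$, with zero set $\mathcal M_{k-1}$. Also $\mathcal M_{-1}=\emptyset$, so $I_0>0$ on $\mathcal M_0$.

Put $c_0=1$, and suppose that $\sum_{j<k}c_jI_j>0$ on $\mathcal M_{k-1}$. On the compact subset of $\mathcal M_k$ where this sum is nonpositive, $I_k$ has a positive lower bound. Hence $\sum_{j\le k}c_jI_j>0$ on $\mathcal M_k$ for all large $c_k$. By induction, $\theta=\sum c_k\theta_k$ satisfies

$$\int\theta\,d\mu>0\quad\text{for all }\mu\in\mathcal M.\tag{10}$$

If $\mathcal M$ is empty, (10) holds trivially.

Suppose that no function $\theta+L\varphi$ is positive on $\Sigma$. By the Hahn–Banach theorem, we can separate the affine space of these functions from the open cone of positive functions in $C(\Sigma)$. This gives a probability measure $\mu$ with

$$\int(\theta+L\varphi)\,d\mu\le0\quad\text{for all }\varphi.$$

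Scaling $\varphi$ shows that $\mu$ is harmonic, which contradicts (10). Hence $\theta+i\partial\bar\partial\varphi$ is a Kähler form for some $\varphi$. ∎

### Proof of Corollary B

(i) Let $S$ be the compact subspace. The universal quotient on $X\times S$ has compact support, and the projection of this support to $X$ is a compact analytic set $Z$. Some power of the ideal of $Z$ annihilates the quotient. That power defines a compact Kähler subspace $X_0\subset X$, and $S$ is a subspace of $\operatorname{Dou}(X_0,\mathcal E|_{X_0})$. Apply Theorem A.

(ii) The graph of $X\to X'$ defines a morphism $X'\to\operatorname{Dou}(X)$. Suppose that two morphisms $R\to X'$ define the same subspace $X_R\subset X\times R$. They agree after composition with the faithfully flat map $X_R\to R$, so they are equal. Thus $X'\to\operatorname{Dou}(X)$ is a proper monomorphism, and hence a closed embedding. Apply Theorem A. ∎

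### Proof of Theorem C

For each integer $j\ge1$, choose $j$ distinct points of $\mathbb P^1\times\{j\}$. Let $X$ be the blow-up of $\mathbb P^1\times\mathbb C$ at all these points. The centres form a closed discrete set. So the usual construction of a Kähler form on a blow-up can be carried out in disjoint balls, and $X$ is Kähler.

Let $B$ be the blow-up of the diagonal in $X\times X$. It is a finite double cover of the Douady space of length-two subspaces. Suppose that the latter is Kähler. Pulling back a Kähler form gives a closed form $\eta$ on $B$ with positive integral over every compact curve.

Let $e_x$ be the exceptional curve over $(x,x)$. The number $\epsilon=\int_{e_x}\eta>0$ does not depend on $x$.

For a smooth compact curve $C\subset X$ and a point $x\notin C$, put

$$b(C)=\int_{\{x\}\times C}\eta.$$

This does not depend on $x$, since $X\setminus C$ is connected. The fibre of the first projection $B\to X$ over $x$ is the blow-up of $X$ at $x$. As $x$ tends to a point $x_0\in C$, the curve $\{x\}\times C$ specializes to the total transform of $C$, which is its strict transform plus $e_{x_0}$. Hence $b(C)>\epsilon$.

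Let $X_s$ be the fibre of $X\to\mathbb C$ over $s$, and fix $x\in X_{-1}$. The fibres $X_0$ and $X_j$ are homologous in $X\setminus\{x\}$, and $X_j$ has $j+1$ smooth components. Therefore $b(X_0)>(j+1)\epsilon$ for every $j$, which is impossible. ∎
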